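# Conformal scaling of the Rényi entanglement entropy in the Lieb–Liniger gas at every repulsive coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the entanglement between an arc and its complement in the exact ground state of $N$ Lieb–Liniger bosons on a ring. For every finite repulsive coupling and every real Rényi index $\alpha>1$, we prove that $S_\alpha=[\frac16(1+\frac1\alpha)+o(1)]\log D$. Here $D$ is the chord length, and the arc grows at least as a power of $N$. This is the prediction of conformal field theory with central charge exactly one, which quantum Monte Carlo had tested to about 10% for $\alpha=2$. We also show that $D^{1/3+o(1)}$ Schmidt states are necessary and sufficient to reach any fixed accuracy. No effective field theory is assumed.

## I. Introduction

The Lieb–Liniger gas [1] is the standard model of interacting bosons in one dimension. Its eigenfunctions are known from the Bethe ansatz, but each is a sum of $N!$ plane waves. The spectrum of the reduced density matrix of a long interval cannot be read off from them.

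Luttinger liquid theory [2] assigns the gas a central charge $c=1$. Conformal field theory then predicts logarithmic growth of its spatial entanglement [3,4]. The prediction is established for free fermions [5], and hence at infinite repulsion.

At finite coupling the evidence is numerical or approximate. Herdman, Roy, Melko and Del Maestro [6] computed $S_2$ by quantum Monte Carlo for $N\le32$ and $0.5\le\gamma\le50$, and found $c=1$ to within about 10%. Continuous matrix product states [7] and Bogoliubov theory [8] give further support. We know of no earlier proof at finite coupling, even of the logarithmic order of growth.

In this paper we derive the leading coefficient from the microscopic Hamiltonian, for every repulsive coupling. An upper bound comes from a concavity property of the wave function, which implies that a few noisy position measurements capture almost all correlations across the cuts. A lower bound comes from local operations that move the entanglement of phonons into pairs of oscillators. An interpolation inequality then makes the two bounds meet at every $\alpha>1$.

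Section II states the result, and Sec. III collects properties of the ground state. Section IV constructs the two local transformations, and Sec. V completes the proof. Two lemmas are proved in the appendices.

## II. Entanglement of an arc

We work at unit density on a ring of length $N$, with

$$H=-\sum_{i=1}^N\partial_i^2+2\gamma\sum_{i<j}\delta(x_i-x_j).$$

Let $A=[0,\ell]$ and let $B$ be its complement. We call the points $0$ and $\ell$ the cuts. Let $\rho_A$ be the reduced density matrix of the ground state $\Psi$, and set

$$S_\alpha=\frac{\log\operatorname{Tr}\rho_A^\alpha}{1-\alpha},\qquad D=\frac N\pi\sin\frac{\pi\ell}N .$$

For $0<\delta<1$, let $R_\delta$ be the least number of eigenvalues of $\rho_A$ whose sum is at least $1-\delta$.

**Theorem.** *Fix $\gamma\in(0,\infty)$ and $\epsilon_0>0$. Let $N\to\infty$ with $N^{\epsilon_0}\le\ell\le N/2$. Then, for every $\alpha\in(1,\infty]$ and $\delta\in(0,1)$,*

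$$\frac{S_\alpha}{\log D}\to\frac16\Big(1+\frac1\alpha\Big),\qquad \frac{\log R_\delta}{\log D}\to\frac13. \tag{1}$$

In particular, $S_2=(\frac14+o(1))\log D$.

Throughout, $C$ and $\kappa$ are positive constants independent of $N$ and $\ell$. The symbol $\mathcal L$ denotes a quantity bounded by a fixed power of $\log N$. All three may change from line to line.

## III. The Lieb–Liniger ground state

The ground state is strictly positive and translation invariant, with energy $E_0\le\pi^2N/3$. We write $\mathbb P$ and $\mathbb E$ for probability and expectation under $\Psi^2$. The excitation energy of $F\Psi$ is

$$\mathcal E(F\Psi)=\langle F\Psi,(H-E_0)F\Psi\rangle=\mathbb E|\nabla F|^2 .$$

### A. Phonons and sum rules

Let $\hat n_k=\sum_ie^{ikx_i}$, with $k\in2\pi\mathbb Z/N$.

**Lemma 1.** *There is $v\in[\kappa,C]$ such that the following hold for $0<|k|\le\pi$.*

*(a) Every eigenstate of momentum $k$ has excitation energy $\omega\ge v|k|/(1+C|k|)$.*

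*(b) If $|k|\log N\le\kappa$, each of the $N|k|/2\pi$ single particle–hole states $\mu$ of momentum $k$ satisfies*

$$\omega=v|k|(1+O(k)),\qquad |\langle\mu|\hat n_k|\Psi\rangle|^2=\frac{2\pi}v\big(1+O(k\log N)\big).$$

The leading terms are known [1,9,10]. We need the uniform error bounds, which are proved in Appendix A.

For a smooth real function $f$ on the ring, let $\hat f(k)=\int fe^{-ikx}dx$ and define

$$\hat n(f)=\sum_if(x_i)-\int f,\qquad \mathcal J_f=\sum_i\big[2f(x_i)\partial_i+f'(x_i)\big],$$

$$\mathcal D_p(f)=\frac1N\sum_{k\ne0}|k|^p|\hat f(k)|^2 .$$

Let $\psi_f$ solve $\psi_f'=v|\partial|f$, where $|\partial|$ is the Fourier multiplier $|k|$. Integration by parts gives

$$\mathbb E\sum_if(x_i)\partial_iF=-\mathbb E\big[F\,\mathcal J_f\Psi/\Psi\big]. \tag{2}$$

**Lemma 2.** *For every $p\ge2$,*

$$\mathcal E(\mathcal J_f\Psi)\le C\mathcal D_2(f)+C\mathcal D_4(f), \tag{3}$$

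$$\|\mathcal J_f\Psi\|^2\le v\mathcal D_1(f)+C\sqrt{\log N}\,\mathcal D_{3/2}(f)+C\mathcal D_2(f), \tag{4}$$

$$\|(\mathcal J_f+\hat n(\psi_f))\Psi\|^2\le C\sqrt{\log N}\,\mathcal D_{3/2}(f)+CN\mathcal D_p(f), \tag{5}$$

$$\|\hat n(f)\Psi\|^2\le C\mathcal D_1(f)+N\mathcal D_p(f). \tag{6}$$

*Proof.* Push $\Psi$ forward by $x\mapsto x+tf(x)$ and put $w=1+tf'$. By translation invariance, the resulting unit vector has

$$\mathcal E(\Psi_t)=\int\Big[e_{\rm kin}(w^{-2}-1)+e_{\rm int}(w^{-1}-1)+\frac{w'^2}{4w^4}\Big]dx,$$

where $e_{\rm kin}+e_{\rm int}=E_0/N$. Dividing by $t^2$ and using lower semicontinuity of $\mathcal E$ gives (3). This is a form of the third-moment sum rule [11].

Let $m_j=N^{-1}\sum_\mu\omega^j|\langle\mu|\hat n_k|\Psi\rangle|^2$. The identity $(H-E_0)\hat n(\varphi)\Psi=-\mathcal J_{\varphi'}\Psi$ gives $m_1=k^2$. With (3) it gives $m_3\le C(k^4+k^6)$, so $m_2\le C(|k|^3+k^4)$. Also $m_0\le N$ for all $k$, and $m_0\le C|k|$ for $0<|k|\le\pi$ by Lemma 1(a). This proves (6).

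Suppose $|k|\log N\le\kappa$. By Lemma 1(b), the states other than single particle–hole pairs contribute at most $C|k|^3\log N$ to $m_1$. They therefore contribute at most $C|k|^{7/2}\sqrt{\log N}$ to $m_2$, by Cauchy–Schwarz, and at most $Ck^2\log N$ to $m_0$. Hence both

$$m_2-v|k|^3\qquad\text{and}\qquad N^{-1}\sum_\mu(\omega-v|k|)^2|\langle\mu|\hat n_k|\Psi\rangle|^2$$

are at most $C|k|^{7/2}\sqrt{\log N}$. For larger $|k|$ we use the general bounds on $m_0$ and $m_2$. Summing against $|\hat f(k)|^2/(Nk^2)$ gives (4) and (5). ∎

### B. Concavity and rigidity

Write $u=\log\Psi$, $u_i=\partial_iu$ and $u_{ij}=\partial_i\partial_ju$.

**Lemma 3.** *In the sector $x_1\le\dots\le x_N\le x_1+N$, we have $u_{ij}>0$ for $i\ne j$, and $u$ is concave.*

The proof is in Appendix B. The geometry matters here, since Robin ground states on general convex domains need not be log-concave [12].

We use four standard facts about log-concave probability densities.

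- **(L1)** Marginals are log-concave [13].
- **(L2)** Every affine function $F$ satisfies $\mathbb E\exp(\kappa|F|/\mathbb E|F|)\le2$, with $\kappa$ universal [13].
- **(L3)** If the support has diameter at most one in some norm, then $\operatorname{Var}F\le\mathbb E\|\nabla F\|_*^2$, where $\|\cdot\|_*$ is the dual norm [14].
- **(L4)** If $-\nabla^2\log\pi\ge\operatorname{diag}(\tau_i)$ on a convex support, then $\mathrm{KL}(\mu\|\pi)\le\frac12\sum_i\tau_i^{-1}\mathbb E_\mu[\partial_i\log(\mu/\pi)]^2$ [15].

For a function $\sigma$ with zero integral, put

$$\Gamma(\sigma)=\mathcal D_{-1}(\sigma)/v=\max_f\Big[2\int\sigma f-v\mathcal D_1(f)\Big]. \tag{7}$$

We identify a sequence $(\sigma_j)$ with the step function equal to $\sigma_j$ on $[j-\frac12,j+\frac12]$. Its Euclidean norm is $|\sigma|$.

**Lemma 4.** *Let $x_1\le\dots\le x_N$ be the distances of the particles from a fixed point, measured in either direction, and let $\xi_j=x_j-j$. Then $\mathbb E\xi_j^2\le C\log(1+j)$. If $\sum\sigma_j=0$ and $1\le b\le N$ is an integer, then*

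$$\Big[\mathbb E\big(\textstyle\sum_j\sigma_j\xi_j\big)^2\Big]^{1/2}\le(1+Cb^{-1/2})\,\Gamma(\sigma)^{1/2}+C\sqrt b\,|\sigma|. \tag{8}$$

*Proof.* Let $g_j=x_{j+1}-x_j$, with $x_0=x_N-N$. Let $\mathbb E_*$ denote the cyclically invariant law of the gaps, with density proportional to $\Psi^2$. It is log-concave, $\mathbb E_*g_0=1$, and $\mathbb EF=\mathbb E_*[g_0F]$ for functions of the gaps.

For $0<|k|\le\pi$, put $\hat\xi_k=\sum_je^{ikj}\xi_j$. The function $\hat\xi_k\exp(ik\sum_jx_j/N)$ is invariant under cyclic relabelling, so it multiplies $\Psi$ to give a bosonic trial state. This state has momentum $k$ and $\mathcal E=N+k^2\mathbb E_*|\hat\xi_k|^2/N$. Lemma 1(a) gives

$$\mathbb E_*|\hat\xi_k|^2\le N\Big(\frac1{v|k|}+C\Big).$$

Thus $F=\sum\sigma_j\xi_j$ has $\mathbb E_*F^2\le\Gamma(\sigma)+C|\sigma|^2$. By (L2), $\mathbb EF^2\le C\mathbb E_*F^2$. The first claim follows by taking $F=\xi_j-\xi_1$, since $0\le x_1\le g_0$.

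Let $F_j$ be $F$ with labels shifted by $j$. The Fourier bound gives $\mathbb E_*(F_j-F)^2\le Cj|\sigma|^2$. Since $\mathbb EF^2=\mathbb E_*[g_jF_j^2]$, (L2) yields

$$(\mathbb EF^2)^{1/2}\le(\mathbb E_*[g_jF^2])^{1/2}+C\sqrt j\,|\sigma|.$$

Average over $0\le j<b$. The mean of these $b$ gaps is $1+O(b^{-1/2})$ in $L^2$, and (8) follows. ∎

## IV. Local transformations of the ground state

We regard $\Psi$ as the square root of the joint density of the configurations $x_A$ and $x_B$. Isometries acting separately in $A$ and $B$ preserve its Schmidt spectrum.

### A. Compression

**Proposition 5.** *After an isometry in $A$, the state $\Psi$ lies within $o(1)$ of a unit vector $\tilde\Psi$ whose von Neumann entanglement entropy is at most $(\frac13+o(1))\log D$.*

The proof uses a Gaussian observation to supply uniform convexity, an idea taken from stochastic localization [16].

*Proof.* Set $\Theta=\log\log N$, $b=\lceil e^{\Theta^2}\rceil$ and $r=b^2$. Then $b$ exceeds every power of $\log N$, while $r=N^{o(1)}$. Let $\Lambda=\Theta^{C_0}$, with $C_0$ large.

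We observe two families of particles:

- the $j$th particle to the right of $0$, for $j\le\ell-r$, with reference position $j$;
- the $j$th particle to the left of $\ell$, for $j\le r+b$, with reference position $\ell-j$.

Suppose observation $i$ has reference position $\bar x_i$, at distance $d_i$ from the nearer cut. Put

$$\tau_i=\frac{\Lambda\log^6(1+d_i)}{d_i},\qquad X_i=\sqrt{\tau_i}\,(x_i-\bar x_i),\qquad Y=X+G,$$

where $G$ is an independent standard Gaussian vector. Observations of the first family with $j>r$ form the *bulk*, and the others form the *edge*. Lemma 4 gives $\mathbb E|X|^2\le\mathcal L$.

Let $\mathcal G$ be the following event:

1. No particle is within $1/\Theta$ of a cut.
2. The number of particles in $A$ satisfies $|N_A-\ell|\le b/2$.
3. In each arc, the $j$th particle from either cut has distance from that cut within $\Theta\log^2(1+j)$ of $j$.

Lemma 4 and (L2) give $\mathbb P(\mathcal G)\to1$. For fixed $N_A$, this event is a product of convex sets in $x_A$ and $x_B$. A prime on a probabilistic quantity denotes conditioning on $\mathcal G$.

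Let $s_i$ be the distance of particle $i$ from the nearer cut. On $\mathcal G$, the observed particles are exactly those in $A$, and $|X|\le\log^6N$. Each particle of $A$ is observed with

$$\tau_i^{-1}\le\frac{\Theta^C(1+s_i)}{\Lambda\log^6(2+s_i)}.$$

Each particle $j$ of $B$ is confined to an interval, determined by $j$ and $N_A$, of length $w_j\le\Theta^C\log^2(2+s_j)$.

*Step 1: $Y$ screens $A$ from $B$.* Let $T_i(R)$ be the sum of $u_{ij}$ over particles $j$ at distance at least $R$ from $x_i$. By translation invariance, $\mathbb E\sum_{x_i\in I}T_i(R)^2=|I|\,t(R)$ for some $t(R)$ and every interval $I$.

Take $|I|=R/2$. Choose $f\ge0$, smooth on the scale $R$, that vanishes on $I$ and equals one at distance at least $R/2$ from it. For $x_i\in I$, Lemma 3 gives

$$0\le2T_i(R)\le2\sum_{j\ne i}u_{ij}f(x_j)=\partial_i(\mathcal J_f\Psi/\Psi).$$

Equation (3) therefore implies $t(R)\le C(R^{-2}+R^{-4})$.

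By (L1), the law of $x_A$ given $(Y,N_A,\mathcal G)$ satisfies the hypothesis of (L4). Conditioning also on $x_B$ changes its logarithmic derivative by $2u_i-\mathbb E'[2u_i|x_A]$. Apply (L4), and then apply (L3) in $x_B$ with the norm $\max_j|y_j|/w_j$. The conditional mutual information obeys

$$I'(x_A:x_B|Y,N_A)\le2\,\mathbb E'\sum_{i\in A}\tau_i^{-1}\Big(\sum_{j\in B}w_ju_{ij}\Big)^2 .$$

Particles $i\in A$ and $j\in B$ are at least $s_i+s_j$ apart. The inner sum is therefore at most

$$\Theta^C\sum_{n\ge0}\log^2(2+2^{n+1}s_i)\,T_i(2^ns_i).$$

Minkowski's inequality and $\mathbb P'\le2\mathbb P$ now give

$$I'(x_A:x_B|Y,N_A)\le\frac{\Theta^C}{\Lambda}\int_{1/\Theta}^\infty\frac{(1+s)(s^{-2}+s^{-4})}{\log^2(2+s)}\,ds\le\frac1\Theta, \tag{9}$$

once $C_0$ is large enough.

*Step 2: most of $Y$ can be discarded.* Put $\epsilon=\log^{-20}N$. Within the bulk coordinates, let $\mathcal V$ be spanned by the eigenvectors of $\mathbb E XX^T$ with eigenvalue above $\epsilon^2$. Then $\dim\mathcal V\le\mathcal L$. Let $Y^0$ consist of the edge and $\mathcal V$ components of $Y$, and let $Y^\perp$ be the rest.

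Set $\hat X=\mathbb E'[X^\perp|Y,x_B]$. By the chain rule and (9),

$$I'(x_A:Y,x_B)\le\log(N+1)+\tfrac12\mathbb E'|X|^2+1\le\log^{12}N.$$

For a fixed unit bulk vector $\theta\perp\mathcal V$, (L2) gives $\mathbb E'e^{\kappa\theta\cdot X/\epsilon}\le C$. Apply the variational inequality for relative entropy with $\theta=\hat X/|\hat X|$, which is a function of $(Y,x_B)$. It gives $\mathbb E'|\hat X|\le C\epsilon\log^{12}N$. Since $|\hat X|\le\log^6N$, we obtain $\mathbb E'|\hat X|^2\to0$.

The logarithmic gradient of the law of $Y^\perp$ given $(Y^0,x_B)$, relative to the standard Gaussian, is $\hat X$. Hence (L4) gives $I'(Y^\perp:x_B|Y^0,N_A)\to0$. Together with (9), this shows that $I'(x_A:x_B|Y^0,N_A)\to0$.

Attach to $A$ a register $y$ with amplitude $\sqrt{p(y|x_A)}$, where $p(y|x_A)$ is the density of $Y^0$. When condition 2 fails, attach any fixed state instead. This is an isometry in $A$. Since $\|\sqrt p-\sqrt q\|^2\le\mathrm{KL}(p\|q)$ and $\mathbb P(\mathcal G)\to1$, the result is within $o(1)$ of

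$$\tilde\Psi=\sqrt{p'(x_A|y,N_A)}\,\sqrt{p(y,x_B)} .$$

The conditional density is chosen arbitrarily where it is undefined.

*Step 3: reduction to second moments.* The first factor of $\tilde\Psi$ is an isometry on the register $(y,N_A)$. By subadditivity it suffices to bound three entropies in the state $\sqrt{p(y,x_B)}$: those of $N_A$, of the edge coordinates, and of $\mathcal V$. The first is $O(\Theta)$, because $\operatorname{Var}N_A\le\mathcal L$.

For a set of $y$ coordinates, the position second moments form the matrix $\mathsf C=1+\mathbb EXX^T$. The momentum second moments form $\mathsf F/4$, where $\mathsf F\le1$ is the corresponding block of the Fisher information matrix of $p(y,x_B)$. The symmetrized mixed moments vanish because the state is real.

Gaussian states maximize entropy at given second moments [17]. The entropy is thus at most $\sum_ng(\nu_n)$, where $\nu_1^2\ge\nu_2^2\ge\cdots$ are the eigenvalues of $\mathsf{CF}$ and

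$$g(\nu)=\tfrac{\nu+1}2\log\tfrac{\nu+1}2-\tfrac{\nu-1}2\log\tfrac{\nu-1}2 .$$

Treating the edge coordinates one at a time gives at most $\Lambda\log^Cr\le\Theta^C$ in total.

*Step 4: the entropy of $\mathcal V$.* Define

$$A'=[r+2b,\ \ell-r-2b],\qquad A''=[r+3b,\ \ell-r-3b],\qquad \eta=\mathcal Lb^{-1/2}.$$

For a unit vector $\theta\in\mathcal V$, let $\sigma_i=\sqrt{\tau_i}\,\theta_i$ on the steps contained in $A''$, and let $\sigma_i=0$ elsewhere. The omitted entries have $\ell^1$ norm at most $\eta$. Also $|\sigma|^2\le\mathcal L/r$ and $\sum|\sigma_i|\le\mathcal L$.

Impose the linear condition $\sum\sigma_i=0$. Then $\Gamma(\sigma)\le\mathcal L$, and Lemma 4 gives

$$\theta^T\mathsf C\theta\le1+\Gamma(\sigma)+\eta. \tag{10}$$

Let $\Gamma_0(\sigma)$ be the maximum in (7) over functions vanishing outside $A'$, and let $f_0$ attain it. Mollify $f_0$ with a bump of radius $b/2$ to obtain $f$. Since $v\mathcal D_1(f_0)=\Gamma_0(\sigma)\le\mathcal L$, Cauchy–Schwarz in Fourier space gives

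$$\|f\|_\infty\le\mathcal L,\qquad \|f'\|_\infty\le\mathcal L/b,\qquad \|f-f_0\|_{L^2}^2\le\mathcal Lb .$$

Put $t_i=\sqrt{\tau_i}f(\bar x_i)$, which vanishes on the edge. These bounds and (4) give

$$\theta\cdot t=\int\sigma f_0+O(\eta),\qquad \|\mathcal J_f\Psi\|^2\le v\mathcal D_1(f_0)+\eta .$$

Moreover, $\sum_jf(x_j)\partial_jX=t+\varrho$, with $|\varrho|\le\|f'\|_\infty|X|$.

Let $t_{\mathcal V}$ be the projection of $t$ on $\mathcal V$. For a test function $F(Y^0,x_B)$, equation (2) and Gaussian integration by parts yield

$$\mathbb E[(\theta+t_{\mathcal V})\cdot\nabla_yF]=\mathbb E\big[F\,\big((\theta-\varrho)\cdot G-\mathcal J_f\Psi/\Psi\big)\big].$$

The Fisher information in the direction $\theta+t_{\mathcal V}$ is therefore at most $1+v\mathcal D_1(f_0)+\eta$. Using $\theta^T\mathsf F^{-1}\theta\ge2\theta\cdot z-z^T\mathsf Fz$ with $z=\theta+t_{\mathcal V}$, we find

$$\theta^T\mathsf F^{-1}\theta\ge1+\Gamma_0(\sigma)-\eta. \tag{11}$$

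The form $\mathcal D_1(f)$ is the Dirichlet integral of the harmonic extension of $f$ to the disc. Map the disc conformally onto $[0,\pi]\times[0,T]$, sending $A''$ to the bottom side and the complement of $A'$ to the top. The cross-ratio of the four corners is of order $(b/D)^2$, so [18]

$$\frac\pi T=\frac2\pi\log\frac Db+O(1).$$

The functions $\cos nx$, $n\ge1$, diagonalize both $\Gamma$ and $\Gamma_0$. These forms correspond to a free top side and a vanishing top side, and their ratio on the $n$th mode is $\coth^2nT$. The min–max principle, with (10) and (11), gives

$$\nu_1\le\mathcal L,\qquad \nu_{n+1}\le(1+\eta)\coth nT .$$

Since $g(e^x)$ is concave and $g(1)=0$, we have $g(\nu\nu')\le g(\nu)+g(\nu')$. The entropy of $\mathcal V$ is therefore at most

$$g(\mathcal L)+g(1+\eta)\dim\mathcal V+\frac1T\int_0^\infty g(\coth x)\,dx=O(\Theta)+\frac{\pi^2}{6T}.$$

This is at most $\frac13\log D+O(\Theta)$. ∎

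### B. Extraction of oscillator pairs

We next use the modular coordinate of the arc [19],

$$s(x)=\log\left|\frac{\sin(\pi x/N)}{\sin(\pi(\ell-x)/N)}\right| .$$

It runs along a strip of width $\pi$ that is conformally equivalent to the disc, with $A$ and $B$ as its two edges. For $|s|\ge1$, both $|dx/ds|$ and the distance to the nearer cut are of order $De^{-|s|}$.

Solving Laplace's equation in the strip shows that $v\mathcal D_1$ acts on the pair $(f|_A,f|_B)$ as the following Fourier multiplier in $s$:

$$\mathsf M(\omega)=\frac{v\omega}{\sinh\pi\omega}\begin{pmatrix}\cosh\pi\omega&-1\\-1&\cosh\pi\omega\end{pmatrix}.$$

For $\omega>0$, the two-oscillator state $\Omega_\omega(z)\propto e^{-z^T\mathsf M(\omega)z/4}$ has Schmidt weights $(1-e^{-2\pi\omega})e^{-2\pi\omega n}$, $n\ge0$.

Fix a large integer $J$ and a small $\eta>0$. Constants may now depend on both. For $1\le j\le J-2$, *scale $j$* consists of the two windows

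$$1-\frac{j+1}J\le\frac{|s|}{\log D}\le1-\frac jJ .$$

Let $W=\log D/[J(1+2\eta)]$. Choose $h\in C_c^\infty(0,1+\eta)$ with $\sum_nh(t+n)^2=1$. In a window starting at $s_0$, take the packets

$$\sqrt{\frac2W}\;h\Big(\frac{s-s_0}W\Big)\times\{\cos\omega s,\ \sin\omega s\},\qquad\omega\in\frac{2\pi\mathbb Z}W\cap[\eta,1/\eta].$$

They are orthonormal in $L^2(ds)$. Each is used once on $A$ and once on $B$, and these two copies form a *pair*. This gives $O(W)$ functions $f_a$ at each scale.

**Proposition 6.** *There is a product of isometries in $A$ and $B$, denoted $V_j$, that acts only at scale $j$ and attaches one oscillator for each $f_a$, such that*

$$\|(1-\Pi_j)V_j\Psi\|\le\mathcal LD^{-j/(4J)}.$$

*Here $\Pi_j$ projects on the states in which at most $k_0=\log N/\sqrt\Theta$ pairs are orthogonal to their $\Omega_\omega$.*

The construction is modelled on the swap isometries used in self-testing [20].

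*Proof.* In this proof, $r=D^{j/J}$ and $\epsilon=\mathcal Lr^{-1/4}$. Call $f$ *regular* if $\mathcal D_p(f)\le\mathcal Lr^{1-p}$ for each fixed $p\ge1$. A function supported near the windows, with $s$-derivatives bounded by $\mathcal L$, is regular. Also $f$ is regular exactly when $\psi_f$ is. Since $r$ is at least a power of $N$, equations (4)–(6) with large $p$ show that regular functions obey

$$\|(\mathcal J_f+\hat n(\psi_f))\Psi\|\le\epsilon,\qquad\|\mathcal J_f\Psi\|+\|\hat n(f)\Psi\|\le\mathcal L. \tag{12}$$

*Step 1: a tail bound.* Let $\varphi$ be regular, with $\Gamma(\varphi')\le\sigma^2$ and $\sigma\ge1/W$. We claim that

$$\mathbb P\big(|\hat n(\varphi)|>\sigma W^{3/4}\big)\le\epsilon^2. \tag{13}$$

Rescale to $\sigma=1$. Write $\varphi=\psi_f$ with $\int f=0$, and put $t=\hat n(\varphi)$. Then

$$\sum_if(x_i)\partial_it=\Gamma(\varphi')+\hat n(f\varphi').$$

The last term has $L^2$ norm at most $\mathcal L/r$, because $rf\varphi'$ is regular.

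Let $\lambda=\sqrt W$ and $F=\min\{1,e^{\lambda(t-W^{3/4})}\}$. Applying (2) to $F^2$ and using (12) gives

$$\mathbb E[(t-2\lambda)F^2]\le\epsilon\,(\mathbb EF^2)^{1/2}.$$

The region $t\le2\lambda+1$ contributes $O(e^{-W^{5/4}})$ to the left side and to $\mathbb EF^2$. Hence $\mathbb EF^2\le C\epsilon^2$. Repeating this for $-\varphi$ proves (13).

*Step 2: conjugate variables.* Each packet has integral $O(W^{-n})$ for every $n$. Subtract a correspondingly small bump in the unused part of its window, obtaining $\tilde f_a$ with $\int\tilde f_a\,ds=0$. Let $\varphi_a$ be supported in that window, with $\varphi_a'=\tilde f_a|s'|$. Then $\int f_a\varphi_{a'}'\,dx=\delta_{aa'}$. Define

$$Q_a=\hat n(\varphi_a),\qquad L_a=\hat n(\psi_{f_a}),\qquad\mathsf M'_{aa'}=\int f_a\,v|\partial|f_{a'}\,dx .$$

The Fourier transform of a packet is concentrated within $O(1/W)$ of $\pm\omega$, with rapidly decaying tails. Replacing the multiplier $\mathsf M$ by its value at $\omega$ therefore causes an error $O(1/W)$ in $L^2(ds)$. It follows that $\mathsf M'$ differs from $\bigoplus\mathsf M(\omega)$ by $O(W^{-1/2})$ in Hilbert–Schmidt norm.

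The form $\Gamma$ has multiplier $\mathsf M^{-1}$, which is bounded for $|\omega|\ge\eta/2$. At smaller frequencies $\mathsf M^{-1}=O(\omega^{-2})$, while the transforms of the $\tilde f_a$ are $O(|\omega|W^{-n})$. So (13) applies to $Q_a$ with $\sigma=C$, and to $(L-\mathsf M'Q)_a$ with $\sigma=C/W$. Outside an event of probability $\epsilon^2$,

$$|Q|\le CW^{5/4},\qquad|L-\mathsf M'Q|^2\le CW^{1/2}. \tag{14}$$

*Step 3: the isometry.* Let $\chi(z)$ be a product of smooth $L^2$-normalized bumps of width $1/W$. Define

$$(V_j\Psi)(z)=U_z\,\chi(Q-z)\,\Psi,\qquad U_z=\exp\Big(\tfrac12\sum_az_a\mathcal J_{f_a}\Big).$$

This is an exact isometry, and it factorizes between $A$ and $B$. The unitary $U_z$ is the pullback by the time-one flow $\Phi_z$ of $\sum z_af_a$. By (14), we may cut off smoothly to $|z|\le W^2$ at a cost $O(\epsilon)$.

Duhamel's formula gives $\partial_{z_a}U_z=\frac12U_z\mathcal J_{f_a^z}$, where $f_a^z$ is $f_a$ transported along the flow and averaged. Consider the functions

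$$f_a^z-f_a,\qquad f_a^z\varphi_{a'}',\qquad\psi_{f_a}-\psi_{f_a}\circ\Phi_z^{-1}.$$

They are supported in the windows, and they and their $s$-derivatives are $O(\mathcal L/r)$, uniformly in $z$. The integrals of the last two are $\delta_{aa'}$ and $(\mathsf M'z)_a$, up to $O(\mathcal L/r)$.

Expand any such family $g_z$ in a Fourier series in $s$, multiplied by a fixed cutoff. The coefficients decay rapidly, uniformly in $z$. Applying (4) and (6) term by term bounds the norms of $\sup_z|\mathcal J_{g_z}\Psi|$ and $\sup_z|\hat n(g_z)\Psi|$ by $\mathcal L/r$.

Now differentiate $V_j\Psi$ in $z_a$. The derivative of $\chi$ cancels the commutator $[\frac12\mathcal J_{f_a^z},\chi]$, up to these small errors. Equation (12) then gives

$$\partial_{z_a}V_j\Psi=-\tfrac12U_zL_a\chi\Psi+O(\epsilon)=-\tfrac12(L+\mathsf M'z)_a\,V_j\Psi+O(\epsilon).$$

In the last expression, $L$ is evaluated at the output configuration $w=\Phi_z^{-1}x$.

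Apply the Gaussian Poincaré inequality in $z$ at fixed $w$, using $\mathsf M'\ge\kappa$. It shows that $V_j\Psi$ is within $O(\epsilon)$ of a function of $w$ times the normalized Gaussian

$$G_w(z)\propto\exp\big(-\tfrac14z^T\mathsf M'z-\tfrac12L(w)\cdot z\big).$$

We have $L(w)=L(x)-\mathsf M'z$ up to an $L^2$ error $\mathcal L/r$, and $|Q(x)-z|\le1$. By (14), $|L(w)|^2\le CW^{1/2}$ except with probability $\epsilon^2$.

*Step 4: counting defects.* For such $w$, in terms of creation operators $a^\dagger$ over $\bigotimes\Omega_\omega$,

$$G_w\propto e^{\frac12a^\dagger\mathsf Ba^\dagger+\beta\cdot a^\dagger}\textstyle\bigotimes\Omega_\omega,\qquad\|\mathsf B\|_{\rm HS}^2\le C/W,\qquad|\beta|^2\le CW^{1/2}.$$

Let $\mathcal N$ be the total number of quanta and put $\mu=W^{1/4}$. A Gaussian integral gives

$$\langle\mu^{\mathcal N}\rangle\le\exp\big(C\mu^2\|\mathsf B\|_{\rm HS}^2+C\mu|\beta|^2\big)\le e^{CW^{3/4}}.$$

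The probability that $\mathcal N>k_0$ is therefore at most $e^{CW^{3/4}}W^{-k_0/4}$. This is smaller than every power of $1/N$. ∎

## V. Rényi entropies at arbitrary coupling

Regard a bipartite vector as an operator between the two factors. Its Schatten norms satisfy

$$\log\|\Psi\|_{2\alpha}=-\frac{\alpha-1}{2\alpha}S_\alpha .$$

The first limit in (1) is thus equivalent to $\|\Psi\|_{2\alpha}=D^{-\Delta_\alpha+o(1)}$, where $\Delta_\alpha=(1-\alpha^{-2})/12$.

Write $o_*$ for a quantity that vanishes when $N\to\infty$, then $\eta\to0$, then $J\to\infty$. Each scale has $2W/\pi$ pairs per unit frequency, and

$$\int_0^\infty\log\|\Omega_\omega\|_{2\alpha}\,d\omega=-\frac\pi{24}(1-\alpha^{-2}).$$

The product $\Omega$ of the ideal pair states over the scales $j\ge xJ$ therefore satisfies

$$\|\Omega\|_{2\alpha}=D^{-(1-x)\Delta_\alpha+o_*}. \tag{15}$$

### A. States with few defects

The ranges of the $\Pi_j$ consist of almost-product states, of the kind introduced in Ref. [21].

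**Lemma 7.** *Let $\Phi$ lie in the range of $\Pi_j$ for all $j\ge xJ$, and let $1<\beta<\alpha<\infty$. With $t=(1-1/\beta)/(1-1/\alpha)$,*

$$\frac{\|\Phi\|_{2\alpha}}{\|\Omega\|_{2\alpha}}\le N^{o(1)}\|\Phi\|_2,\qquad\frac{\|\Phi\|_{2\beta}}{\|\Omega\|_{2\beta}}\le N^{o(1)}\|\Phi\|_2^{1-t}\left(\frac{\|\Phi\|_{2\alpha}}{\|\Omega\|_{2\alpha}}\right)^{t}.$$

*Proof.* For pair $i$, define the projector

$$E_i=\frac{|\Omega_i\rangle\langle\Omega_i^{2\alpha-1}|}{\|\Omega_i\|_{2\alpha}^{2\alpha}},$$

where the power acts on the Schmidt coefficients. Pinching to the diagonal blocks in the Schmidt basis, followed by Hölder's inequality, shows that $E_i$ contracts $\|\cdot\|_{2\alpha}$ on the whole system.

Expand $1=\prod_i[E_i+(1-E_i)]$. Since $(1-E_i)\Omega_i=0$, we obtain

$$\Phi=\sum_{|T|\le Jk_0}\ \prod_{i\in T}(1-E_i)\prod_{i\notin T}E_i\,\Phi=\sum_T\Omega_{T^c}\otimes\phi_T .$$

There are $O(\log N)$ pairs and $Jk_0=o(\log N)$. So the sum has $N^{o(1)}$ terms, and the norms of $\Omega_{T^c}$ and $\Omega$ agree up to $N^{o(1)}$. Contractivity gives

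$$\|\phi_T\|_{2\alpha}\le N^{o(1)}\|\Phi\|_{2\alpha}/\|\Omega\|_{2\alpha}.$$

On a component of $\Phi$ with a given set of defects, at most $2Jk_0$ of the factors act nontrivially. Each is bounded in the Hilbert space norm. Hence $\|\phi_T\|_2\le N^{o(1)}\|\Phi\|_2$.

Both claims now follow from the triangle inequality, using $\|\phi\|_{2\alpha}\le\|\phi\|_2$ and $\|\phi\|_{2\beta}\le\|\phi\|_2^{1-t}\|\phi\|_{2\alpha}^t$. ∎

### B. Lower bound

The $V_j$ act in disjoint regions and commute, so we may replace $\Psi$ by $\prod_jV_j\Psi$. Set $\Pi_0=0$ and write

$$\Psi=\sum_{j=0}^{J-2}\Psi_j,\qquad\Psi_j=(1-\Pi_j)\Pi_{j+1}\cdots\Pi_{J-2}\Psi .$$

Proposition 6, Lemma 7 and (15) give

$$\|\Psi_j\|_{2\alpha}\le D^{-j/(4J)-(1-j/J)\Delta_\alpha+o_*}. \tag{16}$$

Since $\Delta_\alpha<\frac14$, summing over $j$ proves

$$\liminf\frac{S_\alpha}{\log D}\ge\frac16\Big(1+\frac1\alpha\Big),\qquad1<\alpha<\infty. \tag{17}$$

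### C. Number of Schmidt states

Let $p_1\ge p_2\ge\cdots$ be the eigenvalues of $\rho_A$. Hölder's inequality gives

$$\sum_{n\le R}p_n\le(Re^{-S_\beta})^{1-1/\beta}.$$

Take $R=D^{1/3-x}$ with $x>0$, and take $\beta$ close to one. By (17), the right side tends to zero.

The ordered Schmidt weights $\tilde p_n$ of $\tilde\Psi$ differ from $p_n$ by $o(1)$ in $\ell^1$. Since $\tilde p_n\le1/n$, Proposition 5 gives $\sum_n\tilde p_n\log n\le(\frac13+o(1))\log D$.

Under $\tilde p$, the nonnegative variable $\log n/\log D$ thus has mean at most $\frac13+o(1)$. It also exceeds $\frac13-x$ with probability tending to one, for every $x>0$. It therefore converges to $\frac13$ in probability, under $\tilde p$ and under $p$. This proves the second limit in (1).

Since $\operatorname{Tr}\rho_A^\beta\ge2^{-\beta}R_{1/2}^{1-\beta}$, we also have

$$\limsup\frac{S_\beta}{\log D}\le\frac13\qquad\text{for every }\beta>1. \tag{18}$$

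### D. Upper bound

Suppose that $\|\Psi\|_{2\alpha}\le D^{-\Delta_\alpha-x}$ along a subsequence, for some finite $\alpha>1$ and some $x\in(0,1)$. Put $\Phi=\sum_{j<xJ}\Psi_j$, which lies in the range of $\Pi_j$ for all $j\ge xJ$.

Applying (16) to $\Psi-\Phi$ and using (15) gives $\|\Phi\|_{2\alpha}/\|\Omega\|_{2\alpha}\le D^{-x/4+o_*}$. For $1<\beta<\alpha$ we have $t\ge1-1/\beta$, so Lemma 7 yields

$$\|\Phi\|_{2\beta}\le D^{-(1-x)\Delta_\beta-(1-1/\beta)x/4+o_*}.$$

By (16), the same bound holds for $\Psi-\Phi$. Along the subsequence, therefore,

$$\liminf\frac{S_\beta}{\log D}\ge\frac{1-x}6\Big(1+\frac1\beta\Big)+\frac x2 .$$

As $\beta\to1$, the right side tends to $\frac13+\frac x6$, which contradicts (18). This proves (1) for finite $\alpha$. The case $\alpha=\infty$ follows from $S_\infty\le S_\alpha\le\frac\alpha{\alpha-1}S_\infty$. ∎

## VI. Discussion

The central charge extracted from the spatial Rényi entropies of the Lieb–Liniger ground state is exactly one at every repulsive coupling. The deviations of order 10% reported in Ref. [6] therefore do not reflect a dependence of the leading coefficient on $\gamma$. The coupling enters the long-wavelength estimates through the sound velocity $v$, which cancels from both the ratio $\Gamma/\Gamma_0$ and the Schmidt weights of $\Omega_\omega$.

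Three questions remain open.

- The error $o(\log D)$ is too large to determine the additive constant $c_2(\gamma)$ measured in Ref. [6].
- At $\alpha=1$ we obtain $\liminf S_1/\log D\ge\frac13$, and the exact coefficient for the smoothed entropy $\log R_\delta$. An upper bound on $S_1$ itself needs better control of the far tail of the Schmidt spectrum.
- The arc must grow with $N$. Taking the thermodynamic limit first would require a version of Lemma 2 without the factor $\log N$.

## Appendix A: Low-lying states from the Bethe ansatz

Here we prove Lemma 1. Let $\vartheta(x)=2\arctan(x/\gamma)$ and $K=\vartheta'$. The Bethe states are complete [22]. They are labelled by increasing quantum numbers $I_j\in\mathbb Z+\frac{N+1}2$, with rapidities fixed by

$$Z(\mu_j)=I_j,\qquad 2\pi Z(x)=Nx+\sum_l\vartheta(x-\mu_l).$$

In every state $N/2\pi\le Z'\le CN$, and the higher derivatives are $O(N)$. The ground state has $I_j^0=j-\frac{N+1}2$, rapidities $\lambda_j$ and counting function $Z_0$.

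Put $\delta_j=\mu_j-\lambda_j$ and $m=\sum_j|I_j-I_j^0|$. Subtracting the Bethe equations gives

$$N\delta_j+\sum_l\bar K_{jl}(\delta_j-\delta_l)=2\pi(I_j-I_j^0), \tag{A1}$$

with symmetric weights $\bar K_{jl}>0$. The inverse of this linear system is $1/N$ times a doubly stochastic matrix. Hence $\sum|\delta_j|\le2\pi m/N$, and $Z-Z_0$ and its derivatives are $O(m/N)$.

### 1. Energies

Define $q\in[\kappa,C]$ by $Z_0(q)=N/2$, and let $\hat Kf(x)=\frac1{2\pi}\int_{-q}^qK(x-y)f(y)dy$. The dressed charge and dressed energy [23] solve

$$(1-\hat K)\zeta=1,\qquad(1-\hat K)\varepsilon=x^2-\text{const},\qquad\varepsilon(\pm q)=0 .$$

Since $(1-\hat K)\varepsilon'=2x$ and $K(x-y)>K(x+y)$ for $x,y>0$, we have $\varepsilon'(x)\ge2x$ for $x>0$. Pairing the equation for $\zeta'$ with $\varepsilon'$ gives $\zeta(q)\varepsilon'(q)=\int_{-q}^q\zeta$.

A Riemann sum estimate gives $2\pi Z_0'/N=\zeta+O(1/N)$. With $v=\varepsilon'(q)/\zeta(q)$, it follows that

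$$v\,\zeta(q)^2=2\pi+O(1/N). \tag{A2}$$

Let $e=\varepsilon\circ Z^{-1}$ and $s_\pm=Z(\pm q)$. Summing the equation for $\varepsilon$ over the rapidities gives the exact identity

$$E=E_*+\sum_je(I_j)-\int_{s_-}^{s_+}e(s)\,ds, \tag{A3}$$

where $E_*$ does not depend on the state.

First suppose $1\le m\le N/4$. The integers $I_j-I_j^0$ are nondecreasing in $j$, so all displaced quantum numbers lie within $m$ of $\pm N/2$. There $e'=\pm(2\pi v/N)(1+O(m/N))$, and $s_\pm=\pm N/2+O(m/N)$. The Euler–Maclaurin formula applied to (A3) gives

$$\omega=\frac{2\pi vm}N\big(1+O(m/N)\big). \tag{A4}$$

For a general state, call the occupied sites outside $[s_-,s_+]$ and the empty sites inside it defects. Let $\Sigma$ be the sum of their distances to the nearer endpoint. The sum of $e$ over all sites of $[s_-,s_+]$ equals its integral up to $O(1/N)$. Also $|e(s)|\ge\kappa\operatorname{dist}(s,\{s_\pm\})/N$. Thus $\omega\ge(\kappa\Sigma-C)/N$.

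The net number $n_\pm$ of defects assigned to each endpoint satisfies $n_\pm^2\le C(\Sigma+1)$. Shifting the endpoints by these numbers produces a block of $N$ consecutive sites. Consequently, for some integer $t$,

$$\sum_j|I_j-I_j^0-t|\le C(\Sigma+1).$$

Since $k=\frac{2\pi}N\sum_j(I_j-I_j^0)$, the condition $|k|\le\pi$ forces $N|t|\le C(\Sigma+1)$. Hence $\omega\ge(\kappa m-C)/N$.

This bound, (A4) and $m\ge N|k|/2\pi$ prove part (a). Equation (A4) also gives the energies in part (b).

### 2. Form factors

By parity, take $k=2\pi m/N>0$. Replace $I_h^0$ by $I_h^0+m$, where $N-m<h\le N$, and keep the original labels. Equation (A1) gives $\delta_j>0$ and $\sum\delta_j=k$. Hence $F=Z_0-Z$ is positive and of order $k$ on bounded sets, with derivatives $O(k)$.

With $F_j=F(\lambda_j)$ and $z_j=2\pi Z_0'(\lambda_j)$, the Bethe equations give

$$\delta_j=\frac{2\pi F_j}{z_j}\big(1+O(k/N)\big)\quad(j\ne h),\qquad\delta_h=\frac k{\zeta(q)}\big(1+O(k)\big). \tag{A5}$$

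Write $\lambda_{jl}=\lambda_j-\lambda_l$ and $K_{jl}=K(\lambda_{jl})$. Slavnov's formula and the Gaudin–Korepin norm [24], in the form of Eqs. (2.8)–(2.14) of Ref. [10], read

$$|\langle\mu|\hat n_k|\Psi\rangle|=\frac{Nk\,|\det(1+U)|}{\|\lambda\|\,\|\mu\|}\prod_{j\ne h}|2\operatorname{Im}V_j|\prod_{j,l}\Big|\frac{\lambda_{jl}+i\gamma}{\mu_j-\lambda_l}\Big|,$$

where

$$V_j=\prod_l\frac{\mu_l-\lambda_j+i\gamma}{\lambda_{lj}+i\gamma},\qquad U_{jl}=\frac{\delta_j\,(K_{jl}-K_{hl})}{2\operatorname{Im}V_j}\prod_{n\ne j}\Big(1+\frac{\delta_n}{\lambda_{nj}}\Big),$$

$$\|\lambda\|^2=\gamma^N\det\mathsf G_\lambda\prod_{j\ne l}|1+i\gamma/\lambda_{jl}|,\qquad\mathsf G_\lambda=\operatorname{diag}(z_j)-(K_{jl}).$$

We have $V_j=|V_j|e^{-i\pi F_j}$ and $|V_j|=1+O(k)$. Rearranging gives

$$|\langle\mu|\hat n_k|\Psi\rangle|=\frac{Nk\,\mathcal S\,\mathcal C}{|V_h|\delta_h}\,\frac{|\det(1+U)|}{\sqrt{\det\mathsf G_\lambda\det\mathsf G_\mu}}\prod_{j\ne h}\frac{2\sin\pi F_j}{\delta_j}, \tag{A6}$$

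with

$$\mathcal S=\prod_{j,l}\frac{|\mu_j-\lambda_l+i\gamma|}{|\lambda_{jl}+i\gamma|^{1/2}|\mu_{jl}+i\gamma|^{1/2}},\qquad\mathcal C=\prod_{j<l}\Big|1-\frac{\delta_j\delta_l}{\lambda_{jl}\mu_{jl}}\Big|^{-1}.$$

Below, $\simeq$ means equality up to a factor $1+O(k\log N)$.

The logarithm of $\mathcal S$ is a sum of mixed second differences of $\log|x+i\gamma|$, so it is $O(k^2)$.

In $\log\mathcal C$, the pairs containing $h$ contribute at most

$$C\sum_{j\ne h}\frac{km}{|j-h|\,|j-h-m|}\le Ck\log N .$$

For the other pairs, (A5) gives

$$\frac{\delta_j\delta_l}{\lambda_{jl}\mu_{jl}}=\frac{F_j^2}{(j-l)^2}\big(1+O(|j-l|/N)\big).$$

Dropping this error and extending $l$ over all integers other than $j$ changes $\log\mathcal C$ by $O(k^2\log N)$. Euler's product for the sine then gives $\mathcal C\simeq\prod_{j\ne h}\pi F_j/\sin\pi F_j$. Hence

$$\mathcal C\prod_{j\ne h}\frac{2\sin\pi F_j}{\delta_j}\simeq\prod_{j\ne h}z_j .$$

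It remains to estimate the determinants. The matrix $K_{jl}/z_j$ has eigenvalues in $[0,1-\kappa]$ and bounded trace, so $\det\mathsf G_\lambda/\prod_jz_j\ge\kappa$. If a matrix differs from the identity by $O(1/N)$ entrywise, changing its entries by $O(\epsilon/N)$ changes its determinant by $O(\epsilon)$. This follows from the Fredholm expansion and Hadamard's inequality. It gives $\det\mathsf G_\mu\simeq\det\mathsf G_\lambda$.

The product in $U_{jl}$ equals $(1+O(k\log N))(1+O(m/|j-h|))$, while $|K_{jl}-K_{hl}|\le C|j-h|/N$. Therefore

$$U_{jl}=-\frac{K_{jl}-K_{hl}}{z_j}+O\Big(\frac{k\log N}N\Big).$$

Since $\mathsf G_\lambda\mathbf 1=N\mathbf 1$, the rank-one determinant formula gives

$$\det(1+U)\simeq\frac{z_h}N\,\frac{\det\mathsf G_\lambda}{\prod_jz_j}.$$

Substituting in (A6), we find $|\langle\mu|\hat n_k|\Psi\rangle|\simeq k/\delta_h\simeq\zeta(q)$. Equation (A2) completes part (b). ∎

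## Appendix B: Concavity of the wave function

Here we prove Lemma 3 at fixed $N$, by a continuity argument of the type used in Ref. [25]. Translation invariance gives $\sum_ju_{ij}=0$. If the off-diagonal entries are nonnegative, the Hessian is minus a graph Laplacian and $u$ is concave. It therefore suffices to prove $u_{ij}>0$ for $i\ne j$.

In the ordered sector, $\Psi$ is annihilated by $\prod_l(\partial_j-i\lambda_l)$ for each $j$. On solutions of such systems, with bounded order and coefficients, the $L^2$ and $C^2$ norms are uniformly equivalent. Perturbation expansions in $L^2$ therefore hold in $C^2$ on the closed sector. In particular, the Hessian of $u$ depends continuously on $\gamma$.

For small $\gamma$, first-order perturbation theory gives

$$u=\text{const}+\frac\gamma2\sum_{i<j}(x_j-x_i)\Big(1-\frac{x_j-x_i}N\Big)+O(\gamma^2),$$

so $u_{ij}=\gamma/N+O(\gamma^2)>0$. Suppose strict positivity fails at a first value of $\gamma$. There all off-diagonal $u_{ij}$ are nonnegative, and by symmetry $a=u_{12}$ has a zero somewhere on the torus.

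Near a collision plane, with $s=x_q-x_p$,

$$u=U_0+\tfrac\gamma2|s|+U_2s^2+U_3|s|^3+\cdots,$$

where the coefficients depend on the tangential variables. The equation $\Delta u+|\nabla u|^2=-E_0$ gives $U_3=-\gamma U_2/3$, and concavity gives $U_2\le0$. So $a$ is continuous across every collision plane. Its gradient jumps only across $x_1=x_2$, where $a$ has the concave kink $2\gamma U_2|s|$.

Away from the planes, differentiating the equation for $u$ twice gives

$$\Psi^{-2}\nabla\cdot(\Psi^2\nabla a)=-2(u_{11}+u_{22})\,a-2\sum_{l>2}u_{1l}u_{l2}\le C_Na .$$

The kink adds a nonpositive surface term. Thus $a$ is a nonnegative Lipschitz weak supersolution on the whole torus. Since it has a zero, the weak Harnack inequality [26] forces $a\equiv0$.

By symmetry all $u_{ij}$ then vanish, and $u$ is affine in the sector. The $N$ cyclic contact conditions $(\partial_{j+1}-\partial_j)u=\gamma$ now sum to $0=N\gamma$, a contradiction. ∎

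## References

[1] E. H. Lieb and W. Liniger, Phys. Rev. **130**, 1605 (1963); E. H. Lieb, *ibid.* **130**, 1616 (1963).

[2] F. D. M. Haldane, Phys. Rev. Lett. **47**, 1840 (1981).

[3] C. Holzhey, F. Larsen and F. Wilczek, Nucl. Phys. B **424**, 443 (1994); P. Calabrese and J. Cardy, J. Stat. Mech. (2004) P06002.

[4] V. E. Korepin, Phys. Rev. Lett. **92**, 096402 (2004).

[5] B.-Q. Jin and V. E. Korepin, J. Stat. Phys. **116**, 79 (2004); P. Calabrese, M. Mintchev and E. Vicari, Phys. Rev. Lett. **107**, 020601 (2011); H. Leschke, A. V. Sobolev and W. Spitzer, *ibid.* **112**, 160403 (2014).

[6] C. M. Herdman, P.-N. Roy, R. G. Melko and A. Del Maestro, arXiv:1606.03396.

[7] V. Stojevic *et al.*, Phys. Rev. B **91**, 035120 (2015); J. Rincón, M. Ganahl and G. Vidal, *ibid.* **92**, 115107 (2015).

[8] N. Sánchez-Kuntz and S. Floerchinger, arXiv:2011.11076.

[9] A. Shashi, M. Panfil, J.-S. Caux and A. Imambekov, Phys. Rev. B **85**, 155136 (2012).

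[10] J. De Nardis and M. Panfil, arXiv:1411.4537; see also arXiv:1611.00194.

[11] R. D. Puff, Phys. Rev. **137**, A406 (1965).

[12] B. Andrews, J. Clutterbuck and D. Hauer, arXiv:1711.02779.

[13] A. Prékopa, Acta Sci. Math. (Szeged) **34**, 335 (1973); C. Borell, Ark. Mat. **12**, 239 (1974).

[14] F. Della Pietra, N. Gavitone and G. Piscitelli, arXiv:1704.02653.

[15] D. Bakry and M. Émery, Lecture Notes in Math. **1123**, 177 (1985); S. G. Bobkov and M. Ledoux, Geom. Funct. Anal. **10**, 1028 (2000).

[16] R. Eldan, Geom. Funct. Anal. **23**, 532 (2013); A. El Alaoui and A. Montanari, IEEE Trans. Inf. Theory **68**, 7423 (2022).

[17] A. S. Holevo, M. Sohma and O. Hirota, Phys. Rev. A **59**, 1820 (1999).

[18] L. V. Ahlfors, *Conformal Invariants* (McGraw-Hill, 1973), Chap. 4.

[19] P. D. Hislop and R. Longo, Commun. Math. Phys. **84**, 71 (1982).

[20] M. McKague, T. H. Yang and V. Scarani, J. Phys. A **45**, 455304 (2012).

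[21] R. Renner, Nature Phys. **3**, 645 (2007).

[22] T. C. Dorlas, Commun. Math. Phys. **154**, 347 (1993).

[23] V. E. Korepin, N. M. Bogoliubov and A. G. Izergin, *Quantum Inverse Scattering Method and Correlation Functions* (Cambridge, 1993), Chap. I.

[24] N. A. Slavnov, Teor. Mat. Fiz. **82**, 389 (1990); V. E. Korepin, Commun. Math. Phys. **86**, 391 (1982).

[25] I. M. Singer, B. Wong, S.-T. Yau and S. S.-T. Yau, Ann. Scuola Norm. Sup. Pisa **12**, 319 (1985).

[26] D. Gilbarg and N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order* (Springer, 2001), Theorem 8.18.
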